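\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}

\begin{document}

\title[No causal selection in 1-D elastodynamics]{Non-existence of causal selections of entropy solutions for one-dimensional elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L65, 74B20, 35A02, 74N20}
\keywords{elastodynamics, $p$-system, admissibility criteria, selection of solutions, vanishing viscosity, Tsirelson's equation}

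\begin{abstract}
Weak solutions of $u_{tt}=\sigma(u_x)_x$ are not unique, and much work has gone into finding an admissibility criterion or a regularization that picks the right one. We prove that for bounded data this is impossible in general, even if the stress is increasing, strictly convex and analytic. Given any speed $c$, we construct such a stress for which entropy solutions exist but cannot be assigned to the data by any measurable rule that propagates information at speed at most $c$. Consequently every approximation scheme obeying this speed limit fails to converge to an entropy solution for almost every datum in an explicit family. Artificial and viscoelastic vanishing viscosity fail in the same way, along any prescribed sequence of viscosities. The obstruction also occurs within a single stable phase of an Ericksen bar.
\end{abstract}
\maketitle

\section{Introduction}
The longitudinal displacement $u=u(x,t)$ of an elastic bar obeys
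\begin{equation}\label{wave}
u_{tt}=\sigma(u_x)_x,
\end{equation}
where the stress $\sigma$ is the derivative of a stored energy $W$. For the strain and velocity $U=(v,w)=(u_x,u_t)$, this becomes the $p$-system
\begin{equation}\label{sys}
v_t=w_x,\qquad w_t=\sigma(v)_x,\qquad U(\cdot,0)=U_0 .
\end{equation}

For the non-monotone stresses of Ericksen \cite{Er}, Kim and Koh \cite{KK} constructed infinitely many local weak solutions from smooth data. As they recall, such non-uniqueness is commonly blamed on missing constitutive information. The proposed remedies include viscosity and capillarity (Slemrod \cite{Sl}) and kinetic relations (Abeyaratne and Knowles \cite{AK}). Behind this program lies the expectation that \emph{some} rule singles out the physical motion.

For increasing stresses the expectation is justified when the total variation is small: vanishing viscosity converges (Bianchini and Bressan \cite{BB}), and admissible solutions are unique (Bressan and De Lellis \cite{BD}). For large data, DiPerna \cite{Di} and Shearer \cite{Sh} obtained global solutions as subsequential viscous limits, with no information on uniqueness. Bressan \cite[Open Problems 5 and 6]{Br} asks whether the semigroup extends to data of unbounded variation, and whether entropy solutions with bounded data can be non-unique. Under a smallness assumption in $L^\infty$, uniqueness has been proved for classes of rough data by Bressan, Marconi and Vaidya \cite{BMV} and by Cheng, Faile and Krupa \cite{CFK}. In the opposite direction, Chen, Vasseur and Yu \cite{CVY} found non-unique continuous solutions of certain $2\times2$ systems, without an entropy condition. Krupa \cite{Kr} recently found non-unique solutions of a $p$-system that satisfy the energy inequality; there $\sigma''$ changes sign. These examples defeat particular criteria and leave room for better ones.

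In this paper we rule out all measurable criteria that respect a given finite speed of propagation. Let $\sigma$ be smooth, with $\sigma(0)=0$ and $\frac12\le\sigma'\le\frac32$. An \emph{entropy pair} consists of smooth functions $\eta,q$ of $(v,w)$ with $q_v=-\sigma'\eta_w$ and $q_w=-\eta_v$. For $\varphi\in C_c^\infty(\R\times[0,\infty))$, put
\[
\mathcal D_\eta(\varphi)=\iint\big(\eta(U)\varphi_t+q(U)\varphi_x\big)\,dxdt+\int\eta(U_0)\varphi(x,0)\,dx .
\]
We call $U\in L^2_\loc(\R\times[0,\infty))$ an \emph{entropy solution} of \eqref{sys} if $\mathcal D_\eta(\varphi)\ge0$ for all $\varphi\ge0$ and all convex entropies with bounded Hessian. These include $\pm v$, $\pm w$ and the energy $E=\frac12w^2+W(v)$, where $W(0)=0$.

A \emph{selection} on a set $\G$ of data assigns an entropy solution $SU_0$ to each $U_0\in\G$. It is \emph{causal with speed $c$} if, for $U_0,U_0'\in\G$,
\begin{equation}\label{causal}
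U_0=U_0'\ \text{ on }(x_0-R,x_0+R)\quad\Longrightarrow\quad SU_0=SU_0'\ \text{ on }\{|x-x_0|+ct<R\}.
\end{equation}
Measurability refers to the Borel sets of $L^1_\loc$. Our main result, made more precise in section \ref{sec:state}, is the following.

\begin{thm}\label{thm:pre}
For every $c>0$ there is a real-analytic stress with $\frac12\le\sigma'\le\frac32$ and $\sigma''>0$ on $\R$ for which every bounded, compactly supported datum has an entropy solution, but no measurable selection on these data is causal with speed $c$.
\end{thm}

The selection is not assumed to be continuous, to be a semigroup, or to respect any symmetry, and $c$ may far exceed the sound speed. Semiflow selections in the style of Breit, Feireisl and Hofmanov\'a \cite{BFH} are not contradicted, since they come from global optimization and do not assert \eqref{causal}. Our stress is specially constructed and depends on $c$. We prove nothing about polytropic gases or about small data for a given stress.

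The proof builds logical inverters from crossing wave trains and places infinitely many of them at scales shrinking to a point. The solution must then record the parity of infinitely many random choices. This last step is the argument behind Tsirelson's stochastic equation without strong solutions \cite{Ts}, in the discrete form studied by Yor \cite{Yo}. Parity across scales has also been exploited in lattice models by Mailybaev and Raibekas \cite{MR} and in passive transport by Colombo, Crippa and Sorella \cite{CCS}. Our averaging theorem is a form of weakly nonlinear geometric optics; see DiPerna and Majda \cite{DM} and Chen, Junca and Rascle \cite{CJR}.

Section \ref{sec:state} contains the detailed theorem and its corollaries. They are proved in section \ref{sec:main}, assuming a switching result, Theorem \ref{thm:switch}. Section \ref{sec:average} develops the averaging tool, and section \ref{sec:switch} uses it to prove the switching result.

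We write $s_+=\max\{s,0\}$, $\T=\R/\Z$ and $Q_R=(-R,R)\times[0,R)$. For $0<\bar z<1$, $\chi_{\bar z}$ is the $1$-periodic extension of the indicator of $(0,\bar z)$. Throughout,
\[
a=\tfrac12(v-w),\qquad b=\tfrac12(v+w),\qquad \xi=t-x,\qquad \zeta=t+x .
\]

\section{Precise statements of main theorems}\label{sec:state}

We treat two classes of stresses in parallel.

\textbf{(Case I):} $\sigma''>0$ on $\R$. The system is genuinely nonlinear, and the available solutions have finite energy.

\textbf{(Case II):} $(s+1)\sigma''(s)>0$ for $s\ne-1$. This is DiPerna's class, in which bounded solutions are available.

\begin{thm}\label{thm:main}
Let $c\ge9$. In each case there exist a real-analytic stress with $\frac12\le\sigma'\le\frac32$, a compact set $\K\subset L^1(\R;\R^2)$ and a Borel probability measure $\PP$ on $\K$ with the following properties:
\begin{itemize}
\item[(a)] The data in $\K$ are uniformly bounded and supported in $[-2,2]$. They are piecewise constant, and their variation outside $(-\rho,\rho)$ is $O(|\log\rho|)$ as $\rho\to0$.
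\item[(b)] Every bounded, compactly supported datum has an entropy solution. In Case II it has a bounded one.
\item[(c)] If a Borel set $\G\subset\K$ carries a measurable selection that is causal with speed $c$, then $\PP(\G)=0$.
\end{itemize}
\end{thm}

Theorem \ref{thm:pre} follows, because \eqref{causal} becomes weaker as $c$ grows. In the next two corollaries, $\sigma,\K,\PP$ are those of Theorem \ref{thm:main}. The first applies, for instance, to all explicit difference schemes whose numerical speed of propagation is at most $c$.

\begin{coro}\label{coro:scheme}
Let $S_n:\K\to L^1_\loc(\R\times[0,\infty))$ be measurable maps. Assume that $S_nU_0-S_nU_0'\to0$ in $L^1_\loc(\{|x|+ct<R\})$ whenever $U_0=U_0'$ on $(-R,R)$. Then for $\PP$-almost every $U_0$, the sequence $S_nU_0$ does not converge in $L^1_\loc$ to an entropy solution.
\end{coro}

The second concerns artificial viscosity and the viscoelastic bar:
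\begin{align}
&v_t=w_x+\nu v_{xx},&&w_t=\sigma(v)_x+\nu w_{xx},&&U(\cdot,0)=U_0,\label{art}\\
&v_t=w_x,&&w_t=\sigma(v)_x+2\nu w_{xx},&&U(\cdot,0)=U_0*\rho_\nu .\label{kv}
\end{align}
Here $\rho_\nu$ is a standard mollifier supported in $[-\nu,\nu]$. Both problems are globally well posed, as $\sigma$ is Lipschitz.

\begin{coro}\label{coro:visc}
Fix any sequence $\nu_n\to0^+$. For $\PP$-almost every $U_0$, neither the solutions of \eqref{art} nor those of \eqref{kv} converge in $L^1_\loc$ along $\nu_n$. In particular, almost every datum has at least two entropy solutions that are limits of solutions of \eqref{art}.
\end{coro}

Lastly, we return to the problem of \cite{KK}, namely \eqref{wave} on $(0,1)\times(0,T)$ with $u=0$ at both ends. Call a Lipschitz weak solution \emph{single-phase} if $|u_x|\le\frac12$ and it satisfies the entropy inequalities, with initial terms, for all entropies that are convex on $\{|v|\le\frac12\}$.

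\begin{coro}\label{coro:bar}
Given $c$, there exist a time $T>0$, a family of data $(u,u_t)|_{t=0}\in W^{1,\infty}_0\times L^\infty$, and a non-monotone stress satisfying Hypothesis (NC) of \cite{KK} with its phase transition zone in $(1,\infty)$, such that the following holds. Every datum in the family has a single-phase solution, but no measurable selection of single-phase solutions is causal with speed $c$.
\end{coro}

Rules for the nucleation and motion of phase boundaries do not distinguish between these solutions, which contain no phase boundary.

\section{Proof of main theorems}\label{sec:main}

\subsection{An approach by wave packets}
This subsection is only motivation. If $\sigma(s)=s+4\ep f(s)$, then
\[
a_t+a_x+2\ep f(a+b)_x=0,\qquad b_t-b_x-2\ep f(a+b)_x=0 .
\]
A wave train in $a$ with wavelength of order $\ep$ therefore evolves by a scalar conservation law. Its flux is the average of $f(\cdot+b)$ over the opposing train. The train is translated if this flux is affine and is eroded otherwise.

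Take square waves with values $0$ and $1$. If $f(s)=(s-1-k)_+$ with $\frac12<k<1$, an intact train cuts down the peaks of the opposing one, whereas a train already eroded below $k$ does nothing. This is an \emph{inverter}.

If $f(s)=(s-1)_+$, two intact trains cross unharmed, because $(a+b-1)_+=ab$ for $a,b\in\{0,1\}$. An eroded train, however, erodes the opposing one, even a much longer one. This is an \emph{amplifier}.

Adding different constants to different trains makes them see different kinks of $f$. In this way we can chain the two devices and pass one bit from arbitrarily small scales up to scale one. A solution might try to stay halfway between the two values of the bit. We prevent this by choosing at random between two inverters with different thresholds.

\subsection{Proof of Theorem \ref{thm:main}}
The two cases are proved together, in several steps.

\textbf{(Constants):} Let $\Lambda=4c$, $k_A=0.6$, $k_B=0.7$ and $\delta_B'=1/200$. Define, first for $\tau=B$ and then for $\tau=A$ with $\delta_A'=\delta_B$,
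\begin{equation}\label{const}
\mu_\tau=\Big(\frac{\delta_\tau'}{20\Lambda^2}\Big)^2,\qquad \delta_\tau=10^{-6}\mu_\tau e^{-128/\mu_\tau}.
\end{equation}
Thus $\delta_A<\delta_B=\delta_A'<\delta_B'$. Fix an integer $m\ge4$ with $\Lambda^{2-m}\le\delta_A$. The parameter $\ep$ will be chosen last.

\textbf{(Stress):} The $m$ \emph{right types} are the classes $l\in\Z/m\Z$. The $4m$ \emph{left types} are the triples $(l,d,\tau)\in\Z/m\Z\times\{1,2\}\times\{A,B\}$. Number each list starting from $1$. Give the $n$th right type the level $\bar a=3n$ and the $n$th left type the level $\bar b=3(m+1)n$. The absence of a wave has level $0$. All the sums $\bar a+\bar b$ are then distinct multiples of $3$.

We \emph{couple} the left type $(l,d,\tau)$ to the right type $l$ with threshold $\kappa=1$, and to the right type $l-d$ with threshold $\kappa=1+k_\tau$. Let $s_1,\dots,s_{8m}$ be the numbers $\bar a+\bar b+\kappa$ of the coupled pairs, and set $f_0(s)=\sum_n(s-s_n)_+$. For $0\le y\le2$,
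\begin{equation}\label{window}
f_0(\bar a+\bar b+y)=(\text{affine in }y)+
\begin{cases}(y-\kappa)_+&\text{for a coupled pair},\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Define $\sigma(s)=s+4\ep f_\ep(s)$ by $f_\ep(0)=f_\ep'(0)=0$ and
\[
f_\ep''(s)=\sum_n\frac{N_n(s)}{\ep\sqrt\pi}\,e^{-(s-s_n)^2/\ep^2},
\]
where $N_n=1$ in Case I and $N_n(s)=(s+1)/(s_n+1)$ in Case II. Then $\sigma$ is analytic and $\sigma''$ has the required sign. Also $f_\ep\to f_0$ locally uniformly, and for small $\ep$,
\begin{equation}\label{small}
\int|f_\ep''|\le 8m+1,\qquad \int|\sigma''|\le\tfrac12 .
\end{equation}

\textbf{(Data):} A \emph{configuration} $\gamma$ declares each \emph{slot} $j\in\Z$ either empty, written $\gamma_j=\emptyset$, or occupied with a label $\gamma_j=(d,\tau)$. An occupied slot has right type $j$ and left type $(j,d,\tau)$, with levels $\bar a_j$ and $\bar b_j$. Put
\[
I_j=(\Lambda^j,2\Lambda^j),\qquad \lambda_j=\Lambda^j/8,\qquad \mu_j=\mu_\tau\Lambda^j .
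\]
The datum $U_0^\gamma$ is given, for occupied $j$, by
\begin{align*}
a(x,0)&=\bar a_j+\chi_{1/20}\big(x/(\ep\lambda_j)\big)&&\text{if }-x\in I_j,\\
b(x,0)&=\bar b_j+\chi_{1/2}\big(-x/(\ep\mu_j)\big)&&\text{if }x\in I_j,
\end{align*}
and by $a=0$, respectively $b=0$, elsewhere. These data are bounded by a constant $C_m$ depending only on $m$. Dilation by $\Lambda^m$ merely shifts the configuration by $m$ slots.

Let $\Omega=\{A,B,C\}^{\{0,-1,-2,\dots\}}$, with the uniform product measure $\PP$. For $\omega\in\Omega$, leave the slots $j>0$ empty, and for $k\le0$ set
\[
(\gamma_{2k-1},\gamma_{2k})=
\begin{cases}\big(\emptyset,(2,\omega_k)\big)&\text{if }\omega_k\in\{A,B\},\\ \big((1,B),(1,B)\big)&\text{if }\omega_k=C.\end{cases}
\]
Write $U_0^\omega$ for the corresponding datum. The map $\omega\mapsto U_0^\omega\in L^1$ is continuous and injective. Let $\K$ be its image, equipped with the image of $\PP$. Property (a) is clear.

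\textbf{(Admissible class):} To cover \eqref{kv} as well, we enlarge the class of solutions. We say that $U$ is \emph{admissible in $Q_R$} for the datum $U_0$ if there is a measure $\mm\ge0$ on $Q_R$ such that
\begin{gather}
R^{-2}\iint_{Q_R}|U|^2+R^{-1}\mm(Q_R)\le K,\label{adm1}\\
\mathcal D_\eta(\varphi)\ge-\big(\vartheta+\sqrt\ep\,\|D^2\eta\|_\infty\big)\int\varphi\,d\mm .\label{adm2}
\end{gather}
Here \eqref{adm2} is required for all $0\le\varphi\in C_c^\infty(Q_R)$, all $\vartheta\ge0$, and all entropies with bounded $\nabla\eta$ and $D^2\eta$ such that $D^2\eta\ge-\vartheta I$. This notion is invariant under dilations and under $(x,w)\mapsto(-x,-w)$. The constant $K$ is fixed by the next lemma.

\begin{lem}\label{lem:adm}
There is $K=K(m)$, independent of small $\ep$, with the following property. Let $U_0$ be compactly supported with $|U_0|\le C_m$. Then every entropy solution is admissible in every $Q_R$. So is every $L^1_\loc$ limit of solutions of \eqref{art} or \eqref{kv} as $\nu\to0$.
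\end{lem}

\begin{proof}
For an entropy solution, $\mathcal D_E$ is a nonnegative measure. Since $|w\sigma(v)|\le3E$, testing with $(10R-|x|-4t)_+$ gives \eqref{adm1} for $\mm=2\mathcal D_E$. The entropy $\eta+2\vartheta E$ is convex, which gives \eqref{adm2}.

Solutions of \eqref{art} satisfy
\[
E_t-(w\sigma)_x=\nu E_{xx}-\nu(w_x^2+\sigma'v_x^2),
\]
and solutions of \eqref{kv} satisfy
\begin{gather*}
E_t-(w\sigma)_x=2\nu(ww_x)_x-2\nu w_x^2,\\
\big(\tfrac12(w-2\nu v_x)^2+W\big)_t-(w\sigma)_x=-2\nu\sigma'v_x^2 .
\end{gather*}
In the second case $|\nu v_x|\le CC_m$ initially. Integrating against $1/\cosh(x/R)$ and using Gronwall's inequality, we obtain in both cases, for $\nu\le R$,
\begin{equation}\label{energy}
R^{-2}\iint_{Q_{2R}}|U|^2+R^{-1}\nu\iint_{Q_{2R}}|U_x|^2\le C(m).
\end{equation}

For \eqref{art}, put $\tilde U=U$ and $G=0$. For \eqref{kv}, let the subscript $\ell$ denote mollification in $x$ at scale $\ell=\nu/\sqrt\ep$, and put
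\[
\tilde U=(v_\ell,\ w_\ell-\nu\partial_xv_\ell),\qquad
G=4\ep\big[f_\ep(v)_\ell-f_\ep(v_\ell)\big]+\nu^2\partial_x^2v_\ell .
\]
Then $\tilde U$ solves the equations in \eqref{art} with $G_x$ added to the second one. With $L^2$ norms over $Q_R$ on the left and over $Q_{2R}$ on the right,
\[
\|G\|\le C(m)\sqrt\ep\,\nu\|v_x\|,\qquad \|\tilde U_x\|\le C\|U_x\|,\qquad \|\tilde U-U\|\le C\ell\|U_x\| .
\]
So $\tilde U$ has the same limit as $U$, and $\tilde U(\cdot,0)\to U_0$ in $L^1$. Moreover,
\[
\eta(\tilde U)_t+q(\tilde U)_x=\nu\eta(\tilde U)_{xx}+(\eta_wG)_x-\nu D^2\eta(\tilde U_x,\tilde U_x)-G\,\nabla\eta_w\cdot\tilde U_x .
\]
The first two terms on the right tend to zero in distributions. The sum of the last two is at most $(\vartheta+\sqrt\ep\|D^2\eta\|_\infty)\big(\nu|\tilde U_x|^2+G^2/(\ep\nu)\big)$. Take for $\mm$ a weak limit of the last factor; it obeys \eqref{adm1} by \eqref{energy}.
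\end{proof}

\textbf{(Switching result):} For an occupied slot $j$, let
\[
Z_j=\{\xi\in I_j,\ 2\Lambda^j<\zeta<3\Lambda^j\},\qquad
\E_j^k(U)=\frac1{|Z_j|}\iint_{Z_j}(a-\bar a_j-k)_+\,dxdt .
\]
The following theorem is the heart of the matter. It is proved in section \ref{sec:switch}.

\begin{thm}\label{thm:switch}
For all sufficiently small $\ep$, the following holds for every configuration $\gamma$. Let $i<j$ be consecutive occupied slots with $\gamma_j=(j-i,\tau)$, and let $U$ be admissible in $Q_{3\Lambda^j}$ for $U_0^\gamma$. Then:
\begin{itemize}
\item[(i)] $\E_i^{k_\tau}(U)\le\delta_\tau$ implies $\E_j^{0.8}(U)\ge\delta_B'$;
\item[(ii)] $\E_i^{k_\tau+0.1}(U)\ge\delta_\tau'$ implies $\E_j^{0.6}(U)\le\delta_A$.
\end{itemize}
\end{thm}

We now fix such an $\ep$. Call slot $j$ \emph{on} if $\E_j^{0.8}\ge\delta_B'$, \emph{off} if $\E_j^{0.6}\le\delta_A$, and \emph{decided} if it is on or off. Since $\E_j^k$ is non-increasing in $k$, on and off are exclusive. Theorem \ref{thm:switch} gives two rules for consecutive occupied slots $i<j$.
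\begin{itemize}
\item[(R1)] If $i$ is decided, then $j$ is decided and has the opposite state.
\item[(R2)] If $\E_i^{0.7}\le\delta_B$ and $\tau=B$, or if $\E_i^{0.7}>\delta_B$ and $\tau=A$, then $j$ is decided.
\end{itemize}

\textbf{(Parity argument):}

\begin{prop}\label{prop:parity}
Let $\G\subset\Omega$ be Borel, and let $\G\ni\omega\mapsto U^\omega\in L^1(Q_3)$ be measurable. Assume that $U^\omega$ is admissible for $U_0^\omega$ in $Q_R$ for all $R\le3$. Assume also that, for every $k\le0$,
\begin{equation}\label{adapted}
\omega_l=\omega_l'\ \text{ for all }l\le k\quad\Longrightarrow\quad U^\omega=U^{\omega'}\ \text{ on }Z_{2k}.
\end{equation}
Then $\PP(\G)=0$.
\end{prop}

\begin{proof}
For $\omega\in\G$, put $\tau_k(\omega)=B$ if $\E_{2k-2}^{0.7}(U^\omega)\le\delta_B$, and $\tau_k(\omega)=A$ otherwise. By \eqref{adapted}, $\tau_k$ depends only on $(\omega_l)_{l<k}$. The remaining coordinates take finitely many values, so $\tau_k$ extends to a Borel function of $(\omega_l)_{l<k}$ on all of $\Omega$.

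Conditioning successively on the earlier coordinates, we see that $\omega_l\ne\tau_l$ for $n$ consecutive indices $l$ with probability $(2/3)^n$. Hence, almost surely, $\omega_l=\tau_l$ for arbitrarily negative $l$. By (R2) and (R1), for almost every $\omega\in\G$ all occupied slots are decided.

Let $\G'$ be the set of $\omega\in\G$ for which all occupied slots are decided and slot $0$ is on. Let $T_k$ interchange $B$ and $C$ in the $k$th coordinate. Suppose that $\omega,T_k\omega\in\G'$ and $\omega_k\ne A$. The two solutions have the same state at slot $2k-2$, by \eqref{adapted}. By (R1), one of them is inverted once on the way to slot $2k$, and the other twice. Afterwards they are inverted equally often. So they have opposite states at slot $0$, a contradiction. Thus
\[
\PP(\G'\cap T_k\G')\le\PP(\G'\cap\{\omega_k=A\}).
\]
Approximate $\G'$ by sets depending on finitely many coordinates, and let $k\to-\infty$. The left side tends to $\PP(\G')$ and the right side to $\frac13\PP(\G')$. Hence $\PP(\G')=0$. The same argument applies when slot $0$ is off.
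\end{proof}

If $\omega_l=\omega'_l$ for all $l\le k$, then $U_0^\omega=U_0^{\omega'}$ for $|x|<\Lambda^{2k+1}$. On $Z_{2k}$ we have $|x|+ct<(1+\frac52c)\Lambda^{2k}<\Lambda^{2k+1}$. So \eqref{causal} with $x_0=0$ implies \eqref{adapted}. Property (c) now follows from Lemma \ref{lem:adm} and Proposition \ref{prop:parity}.

\textbf{(Existence):} Let $U^\nu$ solve \eqref{art} with a bounded, compactly supported datum. The energy and $\nu\iint|U^\nu_x|^2$ are bounded uniformly in $\nu$. We use two published compactness theorems.
\begin{itemize}
\item \cite{Di}: If $\sigma'>0$ and $(s-s_0)\sigma''(s)>0$ for $s\ne s_0$, then $U^\nu$ is bounded in terms of $\sigma$ and $\|U_0\|_\infty$, and is precompact in $L^1_\loc$.
\item \cite{Sh}: If $\sigma'$ lies between positive constants, $\sigma''\ne0$ everywhere, and $\sigma'',\sigma'''\in L^2\cap L^\infty$, then the above energy bounds make $U^\nu$ precompact in $L^1_\loc$.
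\end{itemize}
The limits are entropy solutions provided the convergence holds in $L^2_\loc$. This is clear in Case II. In Case I we check that $|U^\nu|^2$ is equi-integrable.

Put
\begin{equation}\label{riem}
\Phi(v)=\int_0^v\sqrt{\sigma'},\qquad r_1=\tfrac12(\Phi(v)-w),\qquad r_2=\tfrac12(\Phi(v)+w).
\end{equation}
Since $\Phi''>0$, we have $(\partial_t+\Phi'\partial_x-\nu\partial_x^2)r_1\le0$, and similarly for $r_2$. Hence $r_1,r_2<C_0$ for a constant $C_0>0$ independent of $\nu$.

For large $N$, choose a smooth $H$ with $0\le H''\le2$, $H=0$ on $[-N,\infty)$ and $H''=2$ on $(-\infty,-N-1]$. Define $v_*<0$ by $\Phi(v_*)=C_0-N$, and let $\eta$ be the entropy of Lemma \ref{lem:ent} below. On $\{v\ge v_*,\ r_1,r_2\le C_0\}$, both $\eta$ and $H(r_1)$ vanish, because the interval $J$ of that lemma lies in $[-N,\infty)$. For $v\le v_*$ the lemma gives
\[
D^2\eta\ge-Co_N I,\qquad |\eta-H(r_1)|\le Co_N|U|^2,\qquad o_N:=\int_{-\infty}^{v_*}\sigma''\to0 .
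\]
Also $\eta(U_0)=0$ for large $N$. The entropy balance and the energy bounds therefore give $\int H(r_1)\,dx\le Co_N$, uniformly in $t$ and $\nu$. The same holds for $r_2$. This proves equi-integrability, and hence (b).

Theorem \ref{thm:main} is thus reduced to Theorem \ref{thm:switch} and Lemma \ref{lem:ent}.

\subsection{Proofs of Corollaries \ref{coro:scheme}, \ref{coro:visc} and \ref{coro:bar}}

\begin{proof}[Proof of Corollary \ref{coro:scheme}]
The pairs consisting of a datum and one of its entropy solutions form a closed subset of $\K\times L^2_\loc$, hence a Borel subset of $\K\times L^1_\loc$. So the set $\G$ on which $S_n$ converges to an entropy solution is Borel. The limit is measurable on $\G$ and satisfies \eqref{adapted}. Apply Proposition \ref{prop:parity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:visc}]
Let $U,U'$ both solve \eqref{art} or both solve \eqref{kv}, and put $\varrho=e^{-(|x|+9t)/\nu}$. Multiply the difference of the equations by $(U-U')\varrho$. Since $|\varrho_x|\le\varrho/\nu$ and $\sigma'\le2$, Young's inequality gives
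\[
\frac d{dt}\int|U-U'|^2\varrho\,dx\le0 .
\]
Thus the solutions depend continuously on the datum for fixed $\nu$. If the data agree on $(-R,R)$, then $U-U'\to0$ in $L^2_\loc(\{|x|+9t<R\})$ as $\nu\to0$. On the Borel set of data for which there is convergence along $\nu_n$, the limit is therefore measurable and satisfies \eqref{adapted}. It is admissible by Lemma \ref{lem:adm}, so this set is null. The last assertion follows from the compactness established above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:bar}]
We may assume $c\ge9$. Take Case II. Add to the strain of each $U_0^\omega$ a constant on $(\Lambda,2\Lambda)$, so that the strain has integral zero. The data remain bounded by $C_m$ and are unchanged on $(-\Lambda,\Lambda)$.

DiPerna's solutions for these data are uniformly bounded. By the energy inequality they vanish for $|x|>2\Lambda+3t$. Hence $u=\int_{-\infty}^xv$ solves \eqref{wave} on $(-L,L)\times(0,8)$ with zero end values, if $L$ is large. Any entropy solution on this rectangle is admissible in $Q_R$ for $R\le3$, by the first paragraph of the proof of Lemma \ref{lem:adm}. So Proposition \ref{prop:parity} excludes a measurable causal selection.

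Now translate and dilate $(x,t)$ so that the bar becomes $(0,1)$. Replace $U$ by $\beta U$ and $\sigma$ by $\beta\sigma(\cdot/\beta)$, with $\beta>0$ so small that DiPerna's solutions satisfy $|v|\le\frac12$. Finally, redefine the stress outside $[-\frac34,\frac34]$ so that it satisfies (NC), with phase transition zone in $(1,\infty)$. This does not affect single-phase solutions.
\end{proof}

\section{Averaging of crossing wave trains}\label{sec:average}

In this section we describe the limit $\ep\to0$ of admissible solutions. We need one lemma on scalar conservation laws and one on entropies.

\begin{lem}\label{lem:scalar}
Let $F(t,y)$ be bounded, measurable in $t\in(0,T)$, and convex and uniformly Lipschitz in $y\in[0,1]$. Let $\pi_{t,\theta}$, $\theta\in\T$, be a measurable family of probability measures on $[0,1]$. Assume that for every $k\in[0,1]$,
\begin{equation}\label{mv}
\partial_t\langle\pi,|y-k|\rangle+\partial_\theta\big\langle\pi,\operatorname{sgn}(y-k)\big(F(t,y)-F(t,k)\big)\big\rangle\le0
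\end{equation}
in the weak sense, with initial value $|\chi_{\bar z}-k|$.

Then $\pi_{t,\theta}$ is the Dirac mass at $z(t,\theta)$ for some $z\in C([0,T];L^1(\T))$. The function $z(t,\cdot)$ has mean $\bar z$ and variation at most $2$, and $\int(z-k)_+\,d\theta$ is non-increasing in $t$. Moreover:
\begin{itemize}
\item[(a)] If $\bar z<k<1$ and $\int_0^t\big[F_y(t',k+)-F_y(t',\bar z+)\big]dt'>1$, then $z(t,\cdot)\le k$.
\item[(b)] If $F-G$ is affine in $y$ for $t<t_1$, then
\[
\int z(1-z)(t_1,\theta)\,d\theta\le4\int_0^{t_1}\|G(t,\cdot)\|_\infty\,dt .
\]
\item[(c)] If $F-G$ is affine in $y$ for $t_0<t<t_1$, then for some $\theta_1$,
\[
\|z(t_1,\cdot+\theta_1)-z(t_0,\cdot)\|_{L^1}\le6\Big(\int_{t_0}^{t_1}\!\!\int|G(t,z)|\,d\theta dt\Big)^{1/2}.
\]
\end{itemize}
\end{lem}

We call $z$ the \emph{profile} with flux $F$ and mean $\bar z$.

\begin{proof}
Let $F_N$ be the average of $F$ in $t$ over the dyadic subintervals of $(0,T)$ of generation $N$. Then $\int\|F-F_N\|_\infty dt\to0$. Let $z_N$ be Kru\v zkov's solution with flux $F_N$ and datum $\chi_{\bar z}$. It has variation at most $2$, and it is Lipschitz in time into $L^1$, uniformly in $N$.

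We double the variables between $\pi$ and $z_N$, as in \cite{Kz,Di2}. Use a mollifier of width $h$ in $\theta$, and let the width in $t$ tend to zero. The two entropy fluxes differ by at most $2\|F-F_N\|_\infty$. Hence, for a.e.\ $t$,
\[
\int\langle\pi_{t,\theta},|y-z_N(t,\theta)|\rangle\,d\theta\le Ch+\frac Ch\int_0^T\|F-F_N\|_\infty\,dt' .
\]
Letting $N\to\infty$ and then $h\to0$ proves the assertions preceding (a), with $z=\lim z_N$.

For (a), it suffices by continuity to consider dyadic $t$. Put
\[
\mathcal F=\int_0^tF\,dt',\qquad \mathcal F^*(p)=\max_{0\le y\le1}\big(py-\mathcal F(y)\big),\qquad Y_0(\theta)=\int_0^\theta\chi_{\bar z}.
\]
Apply the Hopf--Lax formula on each dyadic interval. The infimal convolution of conjugates is the conjugate of the sum. So for large $N$ we have $z_N(t,\cdot)=Y'$, where
\[
Y(\theta)=\min_{p\in\R}\big[Y_0(\theta-p)+\mathcal F^*(p)\big].
\]
Let $Y$ be differentiable at $\theta$, and let $p$ be a minimizer. Then $Y'(\theta)\in\partial\mathcal F^*(p)$. Comparing $p$ with $p-1$ gives $\mathcal F^*(p)-\mathcal F^*(p-1)\le\bar z$. If $Y'(\theta)>k$, then
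\[
p\ge\mathcal F'(k+)>\mathcal F'(\bar z+)+1 .
\]
All slopes of $\mathcal F^*$ on $[p-1,p]$ then exceed $\bar z$, a contradiction. This proves (a).

For (b) and (c), pass to the frame moving with the slope of $F-G$. There $z_t+G(t,z)_\theta=0$, so
\[
z(t_1,\cdot)-z(t_0,\cdot)=-g',\qquad g=\int_{t_0}^{t_1}G(t,z)\,dt .
\]
If $t_0=0$, integration over the two arcs on which $\chi_{\bar z}$ is constant gives
\[
\int z(1-z)\le\int_{\{\chi_{\bar z}=1\}}(1-z)+\int_{\{\chi_{\bar z}=0\}}z\le4\|g\|_\infty ,
\]
which is (b). In general $g'$ has variation at most $4$. Thus $\|g'\|_{L^1}\le2\|g\|_{L^1}/h+4h$ for all $h>0$, and (c) follows on optimizing in $h$.
\end{proof}

\begin{lem}\label{lem:ent}
Assume \eqref{small}, and use the notation \eqref{riem}. Let $H$ be smooth with $H''$ bounded, and let $v_*\in\R$. There is an entropy $\eta$ having the same value and gradient as $H(r_1)$ on $\{v=v_*\}$. At a point $(v,w)$ it depends only on the restriction of $H$ to the interval $J$ with endpoints $r_1$ and $\Phi(v_*)-r_2$. With $o(v)=\big|\int_{v_*}^v|\sigma''|\big|$ and an absolute constant $C$,
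\begin{gather*}
|\nabla\eta-\nabla H(r_1)|\le C\,o(v)\sup_J|H'|,\\
|D^2\eta-H''(r_1)\nabla r_1\otimes\nabla r_1|\le C\,o(v)\|H''\|_\infty .
\end{gather*}
\end{lem}

\begin{proof}
Entropies are the solutions of the linear wave equation $\eta_{vv}=\sigma'(v)\eta_{ww}$. Solve it with the stated Cauchy data. The domain of dependence of a point on $\{v=v_*\}$ is $\{r_1\in J\}$. The functions $P_\pm=\eta_v\pm\Phi'\eta_w$ satisfy
\[
(\partial_v\mp\Phi'\partial_w)P_\pm=\pm\frac{\Phi''}{2\Phi'}(P_+-P_-),
\]
with $P_+=0$ and $P_-=\Phi'(v_*)H'(r_1)$ at $v=v_*$. The characteristics for $P_-$ are the level curves of $r_1$. By Gronwall's inequality, $P_+$ and $P_--\Phi'(v_*)H'(r_1)$ are bounded by $Co(v)\sup_J|H'|$. This gives the first estimate.

The derivatives $\partial_wP_\pm$ solve the same system. This gives the second estimate for $\eta_{ww}$ and $\eta_{vw}$, and the equation gives it for $\eta_{vv}$.
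\end{proof}

For a configuration $\gamma$, let $\bar a(\xi)=\bar a_j$ and $\bar b(\zeta)=\bar b_j$ on the occupied intervals $I_j$. Let both functions vanish elsewhere.

\begin{thm}\label{thm:average}
Let $\ep_n\to0$, and let $\gamma^n$ be configurations that agree with $\gamma$ at each fixed slot for large $n$. Let $U^n$ be admissible in $Q_R$ for the stress and datum determined by $\ep_n$ and $\gamma^n$. Along a subsequence, $a^n-\bar a(\xi)$ and $b^n-\bar b(\zeta)$ generate Young measures $\alpha_{\xi,\zeta}$ and $\beta_{\xi,\zeta}$ on
\[
\Delta=\{t>0,\ \xi<R,\ \zeta<R\},
\]
and these are supported in $[0,1]$.

For each occupied $j$ and a.e.\ $\xi\in I_j$, the measure $\alpha_{\xi,\zeta}$ is, for a.e.\ $\zeta$, the distribution of $z(\zeta,\cdot)$. Here $z$ is the profile with mean $1/20$ that starts at $\zeta=-\xi$ and has flux
\begin{equation}\label{flux}
F(\zeta,y)=\frac1{\lambda_j}\int f_0\big(\bar a_j+\bar b(\zeta)+y+y'\big)\,\beta_{\xi,\zeta}(dy').
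\end{equation}
The same holds with $(\xi,\alpha,\bar a)$ and $(\zeta,\beta,\bar b)$ interchanged, with mean $1/2$ and with $\mu_j$ in place of $\lambda_j$.
\end{thm}

\begin{proof}
By the symmetry $(x,w)\mapsto(-x,-w)$, it suffices to treat $a^n$. We drop the index from $\ep_n$. Constants may depend on $m$, $R$ and the test functions, but not on $n$. By \eqref{adm1}, $U^n$ is bounded in $L^2(\Delta)$, so the Young measures represent all nonlinearities of linear growth.

\textbf{(Step 1): Entropies.} Let $H'$ and $H''$ be bounded, and take $\eta$ from Lemma \ref{lem:ent} with $v_*=0$. Then $\nabla\eta$ and $D^2\eta$ are bounded uniformly in $n$, and
\[
|\eta-H(a)|\le C\ep|v| .
\]
If $H$ is convex, then $D^2\eta\ge-C\ep I$.

On $\{v=0\}$ we have $(q-\eta)_w=-\eta_v-\eta_w=0$, so we may normalize $q=\eta$ there. In the coordinates $(a,b)$,
\[
\partial_a(q-\eta)=(1-\sigma')\eta_w=-4\ep f_\ep'(v)\eta_w .
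\]
Also $\eta_w\to-\frac12H'(a)$ locally uniformly. Consequently $|q-\eta|\le C\ep|v|$, and
\begin{equation}\label{QH}
\frac{q-\eta}{2\ep}\to Q_H(a,b):=\int_{-b}^aH'(y)f_0'(y+b)\,dy\quad\text{locally uniformly.}
\end{equation}

\textbf{(Step 2): Independence.} Work in a strip $\{\xi\in I_j\}\cap\Delta$ with $j$ occupied, and put $\theta_n=-\xi/(\ep\lambda_j)$. Let $H,\tilde H\in C_c^\infty(\R)$ and $\psi\in C^\infty(\T)$, and write $\psi_n=\psi(\theta_n)$. Since $\partial_t+\partial_x=2\partial_\zeta$,
\[
2\partial_\zeta(\psi_n\eta)=\psi_n(\eta_t+q_x)+(q-\eta)\partial_x\psi_n-\partial_x\big(\psi_n(q-\eta)\big).
\]
The first term on the right is a bounded sequence of measures, by \eqref{adm2} applied to $\pm\eta$. The second is bounded in $L^1$, because $|\partial_x\psi_n|\le C/\ep$. The third tends to zero in $H^{-1}$. Moreover $\eta(U^n)-H(a^n)\to0$ in $L^2$.

Thus $\partial_\zeta(\psi_nH(a^n))$ is the sum of a bounded sequence of measures and a null sequence in $H^{-1}$. It is also bounded in $W^{-1,\infty}$, so by Murat's lemma it is precompact in $H^{-1}_\loc$. The same is true of $\partial_\xi\tilde H(b^n)$. By the div--curl lemma (see \cite{Da} for both lemmas), the weak limit of $\psi_nH(a^n)\tilde H(b^n)$ is the product of the weak limits of $\psi_nH(a^n)$ and $\tilde H(b^n)$.

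The phase $\theta_n$ is equidistributed modulo $1$. Hence $(\theta_n,a^n-\bar a_j,b^n-\bar b)$ generates a Young measure of the form
\[
d\theta\ \pi_{\xi,\zeta,\theta}(dy)\ \beta_{\xi,\zeta}(dy'),\qquad\text{and}\qquad \alpha_{\xi,\zeta}=\int_\T\pi_{\xi,\zeta,\theta}\,d\theta .
\]

\textbf{(Step 3): The limit inequality.} Let $H$ be convex, and use in \eqref{adm2} a test function $\varphi(\xi,\zeta,\theta_n)\ge0$ supported in the strip, where $\varphi$ is periodic in its last argument. The right side of \eqref{adm2} is $O(\sqrt\ep)$. On the left, the integrand is
\[
2\eta\,\varphi_\zeta+\frac{q-\eta}{\ep\lambda_j}\,\varphi_\theta+O(\ep|v|).
\]
By \eqref{QH}, Step 2 and the form of the data, we obtain
\begin{equation}\label{limit}
\partial_\zeta\langle\pi,H(\bar a_j+y)\rangle+\frac1{\lambda_j}\partial_\theta\big\langle\pi\otimes\beta,\,Q_H(\bar a_j+y,\bar b+y')\big\rangle\le0,
\end{equation}
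with initial value $H(\bar a_j+\chi_{1/20})$ at $\zeta=-\xi$.

Choose $H\ge0$ vanishing exactly on $[\bar a_j,\bar a_j+1]$, and integrate in $\theta$. This shows that $\pi$ is supported in $[0,1]$. Outside the occupied strips the datum of $a^n$ is zero. There, the same argument with test functions independent of $\theta$ shows that $\alpha$ is the Dirac mass at $0$. By symmetry, $\beta$ is supported in $[0,1]$.

Up to a term independent of $\theta$, the flux in \eqref{limit} equals
\[
\Big\langle\pi,\int_k^yH'(\bar a_j+s)F_y(\zeta,s)\,ds\Big\rangle ,
\]
with $F$ given by \eqref{flux}. Let $H$ approximate $|\cdot-\bar a_j-k|$. No derivative in $\xi$ occurs in \eqref{limit}, so by using countably many $k$ and test functions we get \eqref{mv} for a.e.\ fixed $\xi$. Since $f_0$ is convex, Lemma \ref{lem:scalar} applies.
\end{proof}

\section{Proof of switching result}\label{sec:switch}

We now prove Theorem \ref{thm:switch} by contradiction.

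\textbf{(Step 1): Passage to the limit.} Suppose that (i) or (ii) fails along a sequence $\ep_n\to0$. After dilating by powers of $\Lambda^m$, we may assume $0\le j<m$. After passing to a subsequence, $i$, $j$ and $\tau$ are fixed, and the configurations converge slot by slot. Apply Theorem \ref{thm:average} with $R=3\Lambda^j$.

The limit equations are unchanged if $\xi$, $\zeta$ and all $\lambda_l,\mu_l$ are divided by $\Lambda^j$. We do so, and write $k=k_\tau$, $\mu=\mu_\tau$ and $\ell=\Lambda^{i-j}\ge\Lambda^{-2}$. Then
\[
I_j=(1,2),\quad \lambda_j=\tfrac18,\quad \mu_j=\mu,\qquad I_i=(\ell,2\ell),\quad \lambda_i=\ell/8 .
\]
We denote by $\mathsf R_l$ the profiles with $\xi\in I_l$, and by $\mathsf L_l$ those with $\zeta\in I_l$. Put
\[
e^{s}=\int(y-s)_+\,d\alpha,\qquad d^a=\int y(1-y)\,d\alpha,\qquad d^b=\int y(1-y)\,d\beta ;
\]
in $e^s$ the superscript is an index. These are functions of $(\xi,\zeta)$, and statements about them are understood almost everywhere.

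By \eqref{window}, a profile is only translated unless it is crossing a packet to which it is coupled. Every flux is convex, so the integrand in Lemma \ref{lem:scalar}(a) is always nonnegative. It therefore suffices to check the hypothesis of (a) on a single crossing.

The profiles $\mathsf R_i$ are only translated for $2\ell<\zeta<1$, and the profiles $\mathsf R_j$ for $2<\zeta<3$. Hence $\E_i^s(U^n)$ and $\E_j^s(U^n)$ converge to
\[
\bar\E_i^s=\frac1\ell\int_{I_i}e^s(\xi,1)\,d\xi,\qquad \bar\E_j^s=\int_{I_j}e^s(\xi,2)\,d\xi .
\]
It suffices to prove the two implications
\begin{align}
\bar\E_i^{k+0.1}\ge\delta_\tau'\quad&\Longrightarrow\quad\bar\E_j^{0.6}=0,\label{goal2}\\
\bar\E_i^{k}\le\delta_\tau\quad&\Longrightarrow\quad\bar\E_j^{0.8}\ge0.009 .\label{goal1}
\end{align}
Indeed, $0<\delta_A$ and $0.009>\delta_B'$, so they contradict the assumed failure.

\textbf{(Step 2): The inverter cuts down $\mathsf L_j$.} Assume the hypothesis of \eqref{goal2}. On the rectangle $I_i\times I_j$ the threshold is $1+k$. The flux of $\mathsf L_j$ there is, up to an affine function,
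\begin{equation}\label{inv}
y'\mapsto\frac1\mu\int(y+y'-1-k)_+\,\alpha(dy).
\end{equation}
Since $k>\frac12$, the function \eqref{inv} vanishes near the mean $\frac12$. Lemma \ref{lem:scalar}(a) gives, for $k<s<1$ and $\xi\in I_i$,
\begin{equation}\label{cut}
\int_\ell^\xi\alpha_{\xi',\zeta}\big([1+k-s,1]\big)\,d\xi'>\mu\quad\Longrightarrow\quad\beta_{\xi,\zeta}\big((s,1]\big)=0 .
\end{equation}
The conclusion then persists for all larger $\xi$.

We must show that $\mathsf R_i$ survives the crossing. Let
\[
g=\iint(y+y'-1-k)_+\,\alpha(dy)\beta(dy')=\int_k^1\alpha\big((1+k-s,1]\big)\,\beta\big((s,1]\big)\,ds .
\]
By \eqref{cut}, for each $s$ the last integrand has integral at most $\mu$ over $\xi\in I_i$. Hence $\iint_{I_i\times I_j}g\le\mu$. Lemma \ref{lem:scalar}(c), applied to $\mathsf R_i$, gives for $\zeta\in I_j$
\[
e^{k+0.1}(\xi,\zeta)\ge e^{k+0.1}(\xi,1)-6\Big(\frac8\ell\int_{I_j}g(\xi,\zeta')\,d\zeta'\Big)^{1/2}.
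\]
Average over $\xi\in I_i$, and use the Cauchy--Schwarz inequality and \eqref{const}. We get
\[
\frac1\ell\int_{I_i}e^{k+0.1}(\xi,\zeta)\,d\xi\ge\delta_\tau'-\frac{6\sqrt{8\mu}}\ell\ge20\Lambda^2\sqrt\mu-17\Lambda^2\sqrt\mu=3\Lambda^2\sqrt\mu .
\]
Since $\alpha([k+0.1,1])\ge e^{k+0.1}$, it follows that
\[
\int_{I_i}\alpha_{\xi,\zeta}\big([k+0.1,1]\big)\,d\xi\ge3\sqrt\mu>\mu .
\]
By \eqref{cut} with $s=0.9$, the measure $\beta$ is supported in $[0,0.9]$ on $I_j\times I_j$.

\textbf{(Step 3): The amplifier erodes $\mathsf R_j$.} On $I_j\times I_j$ the threshold is $1$. The measure $\beta$ has mean $\frac12$ and is supported in $[0,0.9]$, so
\[
0.5\le0.4+0.5\,\beta([0.4,0.9]) .
\]
The flux of $\mathsf R_j$ therefore satisfies
\[
F_y(\zeta,0.6+)-F_y(\zeta,0.05+)=8\,\beta([0.4,0.95))\ge1.6\qquad(\zeta\in I_j).
\]
By Lemma \ref{lem:scalar}(a), $\mathsf R_j\le0.6$ at $\zeta=2$. This proves \eqref{goal2}.

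\textbf{(Step 4): An eroded $\mathsf R_i$ leaves $\mathsf R_j$ intact.} Assume the hypothesis of \eqref{goal1}. We estimate how far the fluxes of $\mathsf L_j$ and $\mathsf R_j$ are from affine functions. There are three contributions.

First, there are the crossings with much smaller packets. Before reaching $\mathsf R_i$, the profile $\mathsf L_j$ is coupled only to slots $l\le j-m$. Before reaching $\mathsf L_j$, the profile $\mathsf R_j$ is coupled only to slots $l\le j+2-m$. These slots have total lengths at most $2\Lambda^{-m}$ and $2\Lambda^{2-m}$, respectively. On them the non-affine term in \eqref{window} is at most $1$.

Second, on $I_i\times I_j$ the function \eqref{inv} is bounded by $e^k/\mu$. As $e^k$ is non-increasing in $\zeta$, we have $\int_{I_i}e^k\,d\xi\le\ell\delta_\tau\le\delta_\tau$.

Third, for $y,y'\in[0,1]$,
\[
0\le yy'-(y+y'-1)_+=\min\{yy',(1-y)(1-y')\}\le\min\{y(1-y),\,y'(1-y')\}.
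\]
So on $I_j\times I_j$ the flux of $\mathsf R_j$ is within $8d^b$ of an affine function, and that of $\mathsf L_j$ is within $d^a/\mu$ of one.

Lemma \ref{lem:scalar}(b) now gives, on $I_j\times I_j$,
\begin{align*}
d^a(\xi,\zeta)&\le32\Big(2\Lambda^{2-m}+\int_1^\zeta d^b(\xi,\zeta')\,d\zeta'\Big),\\
d^b(\xi,\zeta)&\le\frac4\mu\Big(2\Lambda^{-m}+\delta_\tau+\int_1^\xi d^a(\xi',\zeta)\,d\xi'\Big).
\end{align*}
Put $D(\xi)=2\Lambda^{2-m}+\int_1^2d^b(\xi,\zeta)\,d\zeta$. Then $d^a\le32D$. Since $\Lambda^{2-m}\le\delta_\tau$,
\[
D(\xi)\le\frac{16\delta_\tau}\mu+\frac{128}\mu\int_1^\xi D(\xi')\,d\xi' .
\]
By Gronwall's inequality and \eqref{const},
\[
d^a(\xi,2)\le\frac{512\,\delta_\tau}{\mu}\exp\Big(\frac{128}\mu\Big)<10^{-3}.
\]
Finally, $(y-0.8)_+\ge0.2\,y-y(1-y)$ on $[0,1]$, and $\alpha$ has mean $1/20$. Hence $e^{0.8}(\xi,2)\ge0.01-d^a(\xi,2)\ge0.009$, which is \eqref{goal1}.

This proves Theorem \ref{thm:switch}, and with it all the results of section \ref{sec:state}. \qed

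\end{document}
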